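\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question*}{Question}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\B{\mathbb B}
\def\g{\mathfrak g}
\def\K{\mathcal K}
\def\cR{\mathcal R}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\pa{\partial}
\def\loc{\mathrm{loc}}

\begin{document}
\title[Connections with integrable curvature]{Connections with integrable curvature: optimal gauge estimates and compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the non-abelian counterpart of the $L^1$ inequality of Bourgain--Brezis and Lanzani--Stein. On a ball in $\R^n$, $n\ge3$, every smooth connection with compact connected structure group has a smooth gauge in which
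$$\|A\|_{L^{\frac n{n-1},1}}\le C(n)\,\|F_A\|_{L^1}.$$
The curvature need not be small in any norm, and the constant is independent of the group. We also show that connections with bounded total curvature are precompact modulo gauge in $L^p$ for $p<\frac n{n-1}$. The exponent $\frac n{n-1}$ is sharp in both results.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Let $G$ be a compact connected Lie group with Lie algebra $\g$. A connection on a domain of $\R^n$ is a $\g$-valued one-form $A=\sum_iA_i\,dx_i$. Its curvature $F_A$ has the components
$$F_{ij}=\pa_iA_j-\pa_jA_i+[A_i,A_j].$$
A $G$-valued map $g$, called a gauge, transforms $A$ into
$$A^g=g^{-1}Ag+g^{-1}dg$$
and leaves $|F_A|$ unchanged. A basic analytic problem of gauge theory is to choose $g$ so that $A^g$ is controlled by the curvature.

The fundamental result is due to Uhlenbeck \cite{U}. If $\|F_A\|_{L^{n/2}}$ is small on a ball, there is a Coulomb gauge in which the $W^{1,n/2}$ norm of the connection is bounded by that of the curvature in $L^{n/2}$. She deduced weak compactness modulo gauge for connections with curvature bounded in $L^p$, $p>n/2$. Meyer and Rivi\`ere \cite{MR} and Tao and Tian \cite{TT} replaced the $L^{n/2}$ norm by a scale invariant Morrey norm, which again has to be small. For large $L^2$ curvature in dimension four, global gauges with control in weak $L^4$ were found by Petrache and Rivi\`ere \cite{PR1} and by Wang \cite{W}. Below the exponent $n/2$ the problem is supercritical and much less is known. The main advance there is the compactness theory of Petrache and Rivi\`ere \cite{PR2} for $L^2$ curvature, developed for the Yang--Mills Plateau problem in dimension five.

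For abelian groups the theory reaches all the way down to $p=1$. Bourgain and Brezis \cite{BB1,BB2} and Lanzani and Stein \cite{LS} proved that for $n\ge3$ every one-form $A\in C_c^\infty(\R^n)$ with $d^*A=0$ satisfies
\begin{equation}\label{eq:BB}
\|A\|_{L^{n'}}\le C\|dA\|_{L^1},\qquad n':=\frac n{n-1};
\end{equation}
see also Van Schaftingen \cite{VS}. This does not follow from Calder\'on--Zygmund theory. It rests on a cancellation coming from the fact that $dA$ is closed. Hernandez and Spector \cite{HS}, for $n=3$, and Stolyarov \cite{S}, in general, improved $L^{n'}$ to the Lorentz space $L^{n',1}$. Recent versions on compact manifolds are in \cite{GHS}. Non-abelian estimates of holonomy by curvature were studied by Chanillo and Van Schaftingen \cite{CVS}. These developments lead to the following question.

\begin{question*}
Does every connection in dimension $n\ge3$ have a gauge in which $\|A^g\|_{L^{n'}}\le C\|F_A\|_{L^1}$?
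\end{question*}

If $A$ is in Coulomb gauge and small in $L^n$, one can apply \eqref{eq:BB} to $dA=F_A-A\wedge A$ and absorb the quadratic term. But the $L^1$ norm of the curvature gives no such smallness. Moreover $n'<2$, so the desired estimate does not even control $A\wedge A$ in $L^1$. To our knowledge the question was open for every non-abelian group, including $SU(2)$ in dimension three. We answer it affirmatively, with the Lorentz improvement.

\subsection{Main results}

Fix any $\mathrm{Ad}$-invariant norm $|\cdot|$ on $\g$, and put $|A|=\sum_i|A_i|$ and $|F_A|=\sum_{i<j}|F_{ij}|$. Throughout the paper $n\ge3$, unless stated otherwise.

\begin{theorem}[Gauge estimate]\label{thm:main}
There is a constant $C$, depending only on $n$, with the following property. For every ball $\B\subset\R^n$ and every smooth connection $A$ on $\overline\B$ there is $g\in C^\infty(\overline\B,G)$ such that
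\begin{equation}\label{eq:main}
\|A^g\|_{L^{n',1}(\B)}\le C\|F_A\|_{L^1(\B)}.
\end{equation}
\end{theorem}

The constant depends neither on $G$ nor on the norm. For $G=U(N)$, for instance, \eqref{eq:main} holds uniformly in $N$ for the operator norm and for all Schatten norms. The estimate fails when $n=2$, and $n'$ cannot be replaced by a larger exponent; see Examples \ref{ex:plane} and \ref{ex:exponent}.

Theorem \ref{thm:main} extends to the whole space and to rough connections.

\begin{corollary}\label{cor:rough}
Let $\Omega$ be a ball or $\R^n$. Suppose that $A\in L^2_\loc(\Omega)$ and that the distribution $F_A$ is a finite measure. Then there is $g\in W^{1,n'}_\loc(\Omega,G)$ with
$$\|A^g\|_{L^{n',1}(\Omega)}\le C(n)\,|F_A|(\Omega).$$
\end{corollary}

Our second theorem is a version of Uhlenbeck's compactness theorem for $L^1$ curvature.

\begin{theorem}[Compactness]\label{thm:compact}
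Let $1\le p<n'$, and let $A^{(j)}$ be smooth connections on $\overline\B$ with $\sup_j\|F_{A^{(j)}}\|_{L^1(\B)}<\infty$. Then, along a subsequence, there are $g_j\in C^\infty(\overline\B,G)$ such that $(A^{(j)})^{g_j}$ converges strongly in $L^p(\B)$.
\end{theorem}

This is false for $p=n'$, again by Example \ref{ex:exponent}. We do not claim that the gauges in these results are Coulomb gauges, and we obtain no bounds on the derivatives of $A^g$.

Both theorems come from a gauge invariant inequality of Besov type. Let $h_k^{ij}(x)$ be the distance from the identity of the holonomy of $A$ around the square
$$S^{ij}_k(x)=x+[0,2^{-k}]e_i+[0,2^{-k}]e_j,$$
and let $h_k=\sum_{i<j}h^{ij}_k$. We write $q'=q/(q-1)$.

\begin{theorem}[Holonomy estimate]\label{thm:hol}
Let $1<q<n'$. Every smooth compactly supported connection on $\R^n$ satisfies
$$\sum_{k\in\Z}2^{k(2-n/q')}\|h_k\|_{L^q(\R^n)}\le C(n,q)\,\|F_A\|_{L^1(\R^n)}.$$
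\end{theorem}

The individual terms of this series can all be compared with $\|F_A\|_{L^1}$ by scaling. The content of the theorem is that they are summable.

\subsection{Strategy of the proof}

We do not solve any differential equation for $g$. The proof has three steps.
\begin{enumerate}
\item We measure curvature at scale $2^{-k}$ by $4^kh_k$. The integral of this function increases with $k$ and is at most $\|F_A\|_{L^1}$. A spanning disc can be pushed around any place where curvature concentrates, which is an integral form of the Bianchi identity. This gives a decay estimate of Morrey type, with an error equal to the increment of the integral. The increments telescope, and Theorem \ref{thm:hol} follows.
\item We restrict $A$ to the edges of a cubical grid and extend it homogeneously to the cubes. The resulting connections are singular, but they lie in $L^s$ for $s<2$. Those belonging to two consecutive dyadic grids differ, up to gauge, by an amount controlled by $h_k$.
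\item We choose the position of the grids by averaging, add up the differences, and smooth the gauge.
\end{enumerate}

Paying for concentration with increments of an $L^1$ norm is an idea of Ayoush, Stolyarov and Wojciechowski \cite{ASW} and Stolyarov \cite{S}, who use it for linear constraints. Here it is carried out using only the subadditivity of holonomy. The second step follows the pattern of the Federer--Fleming deformation theorem \cite{FF}. Gauge fixing through successive dyadic lattices also appears in Chevyrev's work in dimension two \cite{Ch}, and distances between gauge orbits play a central role in \cite{PR2}.

Section \ref{sec:pre} collects preliminaries. Theorem \ref{thm:hol} is proved in Section \ref{sec:decay} and the deformation lemma in Section \ref{sec:def}. We prove Theorem \ref{thm:main} and Corollary \ref{cor:rough} in Section \ref{sec:gauge}. Section \ref{sec:compact} contains the proof of Theorem \ref{thm:compact} and the examples.

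We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $n$ and on the Lebesgue exponents involved. We put $r_k=2^{-k}$. For a cube $Q$, the concentric cube with $\lambda$ times its side is $\lambda Q$.

\section{Preliminaries and auxiliary results}\label{sec:pre}

Both sides of \eqref{eq:main} scale in the same way under $A\mapsto\lambda A(\lambda\,\cdot)$. We therefore take $\B$ to be the unit ball, and write $\B_r$ for the concentric ball of radius $r$.

The universal cover of $G$ is $K\times\R^d$, where $K$ is compact and simply connected. It has the same Lie algebra and the same adjoint action as $G$. Gauges with values in the cover project to gauges with values in $G$, and the projection does not increase distances. So in the proofs of the three theorems we may assume that
$$G=K\times\R^d,$$
realized as a closed matrix group. A map into $G$ is called bounded if its values lie in a compact set.

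\subsection{Function spaces and gauge orbits}

On $L^{n',1}$ we use the norm $\int_0^\infty|\{|f|>t\}|^{1/n'}\,dt$. If $q<n'<s$ and $\frac1{n'}=\frac{1-\theta}q+\frac\theta s$, then Chebyshev's inequality gives
\begin{equation}\label{eq:interp}
\|f\|_{L^{n',1}}\lesssim\|f\|_{L^q}^{1-\theta}\|f\|_{L^s}^\theta .
\end{equation}

Let $\cG$ be the group of bounded maps $\B\to G$ which belong to $W^{1,s}$ for all $s<2$. Let $X$ be $L^{n',1}(\B)$, or $L^p(\B)$ with $1\le p<2$. For $\g$-valued one-forms $A,B\in\bigcap_{s<2}L^s(\B)$ set
$$\delta_X(A,B)=\inf_{g\in\cG}\|A^g-B\|_X .$$
We have $(A^g)^{g'}=A^{gg'}$ and $|A^g-B^g|=|A-B|$. Hence $\delta_X$ is symmetric, satisfies the triangle inequality, and is unchanged when either argument is transformed by an element of $\cG$.

\begin{lemma}\label{lem:smooth}
Let $A$ be smooth on $\overline\B$ and $g\in\cG$. There are $g_j\in C^\infty(\overline\B,G)$ with $A^{g_j}\to A^g$ in $L^{n',1}(\B)$.
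\end{lemma}

\begin{proof}
Fix $s\in(n',2)$. By Bethuel's theorem \cite{B} (see also \cite{H}), smooth maps are dense in $W^{1,s}(\B,K)$ when $1\le s<2$ and $K$ is a compact simply connected manifold. Approximate the $K$-component of $g$ by this theorem and the $\R^d$-component in the usual way, with convergence in $W^{1,s}$ and almost everywhere. Then $A^{g_j}\to A^g$ in $L^s(\B)$, which embeds in $L^{n',1}(\B)$.
\end{proof}

\subsection{Holonomy}

For $U\in G$ let $\ell(U)$ be the infimum of $\int|V'V^{-1}|$ over Lipschitz paths $V$ from $1$ to $U$. Since the norm is $\mathrm{Ad}$-invariant,
$$\ell(UU')\le\ell(U)+\ell(U'),\qquad \ell(U'UU'^{-1})=\ell(U)=\ell(U^{-1}).$$
The transport of a smooth connection $A$ along a path $c:[0,1]\to\R^n$ is $P_c=P(1)$, where $P'=-A(c')P$ and $P(0)=1$. It satisfies $\ell(P_c)\le\int|A(c')|$. The transport of $A^g$ is $g(c(1))^{-1}P_c\,g(c(0))$. For a closed path put
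$$h(c)=\ell(P_c).$$
This number does not depend on the gauge, the base point or the orientation. In this notation $h^{ij}_k(x)=h(\pa S^{ij}_k(x))$. We use three standard facts.

\smallskip
(H1) Let $c$ be a closed edge path in a cubical grid. Suppose that, up to backtracking, $c$ is a product of conjugates of the boundaries of squares $\sigma_1,\dots,\sigma_J$, taken with either orientation. Then $h(c)\le\sum_ih(\pa\sigma_i)$. In particular, if an embedded disc $D$ is a union of squares of the grid, then
$$h(\pa D)\le\sum_{\sigma\subset D}h(\pa\sigma).$$

(H2) For $S=S^{ij}_k(x)$ we have $h(\pa S)\le\int_S|F_{ij}|$. To see this, choose a gauge on $S$ with $A_j=0$ everywhere and $A_i=0$ on the side $x+[0,r_k]e_i$. Then $\pa_jA_i=-F_{ij}$, and only the opposite side contributes to the holonomy.

(H3) Let $Q$ be a cube or a ball with centre $z$, and let $\gamma(x)$ be the transport along the segment from $z$ to $x$. Then
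$$A^\gamma(x)=\int_0^1t\,F_{A^\gamma}(z+t(x-z))(x-z,\cdot)\,dt,$$
so that $|A^\gamma|\lesssim\operatorname{diam}(Q)\sup_Q|F_A|$ on $Q$.

\subsection{Reduction to compact support}

Let $A\in L^2_\loc$ and suppose that $F_A$ is a measure. If a subscript $\varepsilon$ denotes mollification, then
\begin{equation}\label{eq:moll}
F_{A_\varepsilon}-(F_A)_\varepsilon\to0\quad\text{in }L^1_\loc .
\end{equation}
Indeed, the components of the difference are $[(A_i)_\varepsilon,(A_j)_\varepsilon]-[A_i,A_j]_\varepsilon$.

\begin{lemma}\label{lem:ext}
Let $A$ be smooth on $\overline\B$ and $\varepsilon>0$. There is a smooth connection $\tilde A$ on $\R^n$, compactly supported in $\B_3$, with
$$\|\tilde A-A\|_{L^2(\B)}\le\varepsilon,\qquad \|F_{\tilde A}\|_{L^1(\R^n)}\lesssim\|F_A\|_{L^1(\B)}+\varepsilon .$$
\end{lemma}

\begin{proof}
By Fubini's theorem there is $z\in\B_{1/2}$ with
$$\int_\B|F_A(y)|\,|y-z|^{2-n}\,dy\lesssim\|F_A\|_{L^1(\B)}.$$
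Define a Lipschitz map $\Phi:\R^n\to\overline\B$ by $\Phi(x)=x$ on $\B$, by $\Phi=z$ outside $\B_2$, and by
$$\Phi(t\omega)=z+(2-t)(\omega-z)\qquad\text{for }|\omega|=1,\ 1\le t\le2.$$
On the shell $1<|x|<2$ the map $\Phi$ is injective and $|\Phi-z|$ is comparable to $2-t$. There we also have $|\Lambda^2D\Phi|\lesssim2-t$ and $|\det D\Phi|\gtrsim(2-t)^{n-1}$. A change of variables gives $\|\Phi^*F_A\|_{L^1(\R^n)}\lesssim\|F_A\|_{L^1(\B)}$.

The form $\Phi^*A$ is bounded, equals $A$ on $\B$, and vanishes outside $\B_2$. Its distributional curvature is $\Phi^*F_A$. By \eqref{eq:moll}, a sufficiently fine mollification of $\Phi^*A$ has the required properties.
\end{proof}

\section{Holonomy estimates via decay}\label{sec:decay}

In this section $A$ is smooth and compactly supported, $m=\|F_A\|_{L^1(\R^n)}$, and $1<q<n'$. The functions $h_k$ are continuous and compactly supported. Define
$$f^{ij}_k=r_k^{-2}h^{ij}_k,\qquad f_k=\sum_{i<j}f_k^{ij},\qquad M_k=\int_{\R^n}f_k .$$
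By (H2) and Fubini's theorem, $M_k\le m$.

\subsection{Monotonicity and decay}

Let $k\le l$. The square $S^{ij}_k(x)$ is the union of $4^{l-k}$ squares $S^{ij}_l(x+v)$. By (H1), the \emph{deficit}
\begin{equation}\label{eq:deficit}
d^{ij}_{kl}(x)=4^{k-l}\sum_vf^{ij}_l(x+v)-f^{ij}_k(x)=r_k^{-2}\Big(\sum_vh^{ij}_l(x+v)-h^{ij}_k(x)\Big)
\end{equation}
is nonnegative. With $d_{kl}=\sum_{i<j}d_{kl}^{ij}$ we get
\begin{equation}\label{eq:mono}
\int_{\R^n}d_{kl}=M_l-M_k\ge0 .
\end{equation}

Let $\cD_k$ be the family of dyadic cubes of side $r_k$. If $Q\in\cD_k$, then $Q-v\subset3Q$ for every $v$ in \eqref{eq:deficit}. Integrating \eqref{eq:deficit} over $3Q$ therefore gives
\begin{equation}\label{eq:coarse}
\int_Qf_l\le\int_{3Q}(f_k+d_{kl}).
\end{equation}

The next lemma says that $f_l$ cannot concentrate in a small cube unless the deficit is large.

\begin{lemma}\label{lem:decay}
Let $l=k+L$ with $L\ge3$, and put $\Lambda=2^L$. If $P\in\cD_l$ is contained in $Q\in\cD_k$, then
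$$\int_Pf_l\lesssim\Lambda^{-1}\int_{3Q}f_l+\Lambda^2\int_{3Q}d_{kl},$$
with a constant independent of $L$.
\end{lemma}

\begin{proof}
It suffices to estimate $\int_Pf_l^{12}$. Since $n\ge3$, we may use the direction $e_3$. Fix $x\in P$, and describe sets in the coordinates in which $x$ is the origin and $r_l$ is the unit of length. All squares below belong to the integer grid in these coordinates.

In the $(e_1,e_2)$-plane consider the squares
$$S=[-\Lambda/2,\Lambda/2]^2,\qquad S_a=[-a,1+a]^2,\quad a=1,\dots,\Lambda/4 .$$
Each $S_a$ contains $S^{12}_l(x)=[0,1]^2$ and lies in the interior of $S$. Also $S=S^{12}_k(x')$, where $x'=x-\frac12r_k(e_1+e_2)$.

Let $\Gamma_a$ be the union of the top and the four sides of the box $S_a+[0,a]e_3$. Replacing $S_a$ by $\Gamma_a$ in $S$ gives another embedded disc with boundary $\pa S$. By (H1),
$$h(\pa S)\le\sum_{\sigma\subset S}h(\pa\sigma)-\sum_{\sigma\subset S_a}h(\pa\sigma)+\sum_{\sigma\subset\Gamma_a}h(\pa\sigma),$$
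where $\sigma$ runs over unit squares. In view of \eqref{eq:deficit}, this implies
$$h^{12}_l(x)\le\sum_{\sigma\subset S_a}h(\pa\sigma)\le r_k^2\,d^{12}_{kl}(x')+\sum_{\sigma\subset\Gamma_a}h(\pa\sigma).$$
The caps $\Gamma_a$ are pairwise disjoint. Averaging over $a$, we find
$$h^{12}_l(x)\le r_k^2\,d^{12}_{kl}(x')+\frac4\Lambda\sum_{w\in r_l\Z^n,\ |w|_\infty\le r_k}h_l(x+w).$$
The cubes $P+w$ do not overlap and lie in $3Q$, and $x'\in3Q$. Integrating over $x\in P$ and dividing by $r_l^2$ completes the proof.
\end{proof}

\subsection{Summation over scales}

Set
$$b_k=\Big(\sum_{Q\in\cD_k}\Big(\int_Qf_k\Big)^q\Big)^{1/q}.$$
Clearly $b_k\le M_k\le m$.

\begin{proposition}\label{prop:sum}
We have $\sum_{k\in\Z}b_k\lesssim m$.
\end{proposition}

\begin{proof}
Let $l=k+L$ and $\Lambda=2^L$ be as in Lemma \ref{lem:decay}. For $Q\in\cD_k$ put
$$X_Q=\int_{3Q}(f_l+\Lambda^3d_{kl}).$$
The lemma gives $\int_Pf_l\lesssim\Lambda^{-1}X_Q$ for every $P\in\cD_l$ contained in $Q$. Hence
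$$b_l^q\lesssim\sum_{Q\in\cD_k}(\Lambda^{-1}X_Q)^{q-1}\int_Qf_l\le\Lambda^{1-q}\sum_{Q\in\cD_k}X_Q^q .$$
By \eqref{eq:coarse}, applied to the cubes of $\cD_k$ in $3Q$, we have $X_Q\lesssim\int_{5Q}(f_k+\Lambda^3d_{kl})$. We bound the $\ell^q$ norm of the deficit terms by their $\ell^1$ norm and use \eqref{eq:mono}. This gives
$$b_{k+L}\le C_0\Lambda^{-1/q'}\big(b_k+\Lambda^3(M_{k+L}-M_k)\big),$$
where $C_0=C_0(n,q)$ does not depend on $L$. Fix $L=L(n,q)\ge3$ so that $C_0\Lambda^{-1/q'}\le\frac12$.

Since $M_k$ is nondecreasing and takes values in $[0,m]$, we have $\sum_k(M_{k+L}-M_k)\le Lm$. Summing over $|k|\le J$ and using $b_k\le m$, we obtain
$$\sum_{|k|\le J}b_k\le Lm+\sum_{|k|\le J}b_{k+L}\le\frac12\sum_{|k|\le J}b_k+(1+\Lambda^3)Lm .$$
We absorb the first term on the right and let $J\to\infty$.
\end{proof}

\subsection{From averages to individual loops}

The numbers $b_l$ control the averages
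$$H_l(y)=r_l^{-n}\int_{y+[0,r_l]^n}h_l .$$
Indeed, $H_l\le r_l^{2-n}\int_{3P}f_l$ on each $P\in\cD_l$, so that
\begin{equation}\label{eq:H}
\|H_l\|_{L^q}\lesssim r_l^{2-n/q'}b_l .
\end{equation}
It remains to estimate $h_k$ itself by these averages.

\begin{proof}[Proof of Theorem \ref{thm:hol}]
Fix $i<j$ and $k$, and let $c=\pa S^{ij}_k(0)$. For $l>k$ let $V_l$ be the set of points of $r_l\Z^n$ whose distance from $c$ in the maximum norm is at most $2r_l$. Then $\#V_l\lesssim2^{l-k}$. We claim that
\begin{equation}\label{eq:slide}
|h(c+y+w)-h(c+y)|\lesssim\sum_{v\in V_l}h_l(y+v)
\end{equation}
for all $y\in\R^n$ and $w\in\{0,r_l\}^n$.

To see this, regard $c+y$ as an edge path in the grid $y+r_l\Z^n$, and translate it by one coordinate of $w$ at a time. Under a translation by $r_le_\nu$, each edge not parallel to $e_\nu$ sweeps out one square of the grid. Up to conjugation and backtracking, the new loop is the old one multiplied by conjugates of the boundaries of these squares. All the squares have their base corners in $y+V_l$, and each occurs a bounded number of times. This proves \eqref{eq:slide}.

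Let $\epsilon_l$, $l>k$, be independent random vectors, uniformly distributed in $\{0,1\}^n$. For $l\ge k$ put $\xi_l=\sum_{l'>l}r_{l'}\epsilon_{l'}$. Then $\xi_l$ is uniformly distributed in $[0,r_l]^n$, $\xi_l\to0$, and $\xi_{l-1}=\xi_l+r_l\epsilon_l$. Telescoping \eqref{eq:slide}, and using the continuity of $h^{ij}_k$, we get
$$h^{ij}_k(x)\lesssim h^{ij}_k(x+\xi_k)+\sum_{l>k}\sum_{v\in V_l}h_l(x+\xi_l+v).$$
Taking expectations yields
$$h^{ij}_k(x)\lesssim H_k(x)+\sum_{l>k}\sum_{v\in V_l}H_l(x+v).$$
By Minkowski's inequality and \eqref{eq:H},
$$r_k^{n/q'-2}\|h_k\|_{L^q}\lesssim r_k^{n/q'-2}\sum_{l\ge k}2^{l-k}r_l^{2-n/q'}b_l=\sum_{l\ge k}2^{-(l-k)(1-n/q')}b_l .$$
Since $q<n'$, we have $1-n/q'>0$. We sum over $k$ and apply Proposition \ref{prop:sum}.
\end{proof}

\section{Deformation onto a grid}\label{sec:def}

\subsection{Homogeneous extension}

Let $\K$ be a cubical grid of mesh $r$ in $\R^n$. Its faces are closed and may have any dimension. Those of dimension $n$ are called cubes.

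A \emph{$\K$-form} $B$ is a family of $\g$-valued one-forms $B_\sigma$, one on each face $\sigma$ of positive dimension, with $B_\sigma\in L^s(\sigma)$ for all $s<2$. No compatibility between different faces is required.

A \emph{$\K$-gauge} $g$ is a family of bounded maps $g_\sigma:\sigma\to G$, one on each face, with $g_\sigma\in W^{1,s}(\sigma)$ for all $s<2$. Here we do require that the trace of $g_\sigma$ on each facet $\sigma'$ of $\sigma$ be $g_{\sigma'}$. The members of the family belonging to cubes then fit together to a map in $W^{1,s}_\loc(\R^n)$, whose restriction to $\B$ lies in $\cG$.

The form $B^g$ is defined face by face. We use the same terms on subcomplexes of $\K$. If $\K'$ is the subdivision of $\K$ with mesh $r/2$, every face of $\K$ is a union of faces of $\K'$ of the same dimension. Hence $\K'$-forms and $\K'$-gauges define $\K$-forms and $\K$-gauges.

For a face $\sigma$ of dimension $j\ge2$, let $\pi_\sigma$ be the radial projection from its centre onto $\pa\sigma$. We have $\int_0^1t^{j-1-s}\,dt<\infty$ for $s<2$. So, for a form $\omega$ given on the facets of $\sigma$, integration along rays shows that
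\begin{equation}\label{eq:hom}
\|\pi_\sigma^*\omega\|_{L^s(\sigma)}\lesssim r^{1/s}\|\omega\|_{L^s(\pa\sigma)},\qquad 1\le s<2 .
\end{equation}
If $u$ is a gauge on $\pa\sigma$, then $u\circ\pi_\sigma$ lies in $W^{1,s}(\sigma)$ for $s<2$, has trace $u$, and satisfies $d(u\circ\pi_\sigma)=\pi_\sigma^*du$. Indeed, this is clear away from the centre, the derivative is in $L^s$ by \eqref{eq:hom}, and a point is removable for bounded maps when $j\ge2$.

Given a form $a$ on the edges of $\K$, define a $\K$-form $\cR a$ by induction on the dimension:
$$\cR a=a\ \text{ on edges},\qquad(\cR a)_\sigma=\pi_\sigma^*\big((\cR a)|_{\pa\sigma}\big)\ \text{ if }\dim\sigma\ge2 .$$
In the same way, a Lipschitz map $\gamma$ from the $1$-skeleton into $G$ extends to a $\K$-gauge $\cR\gamma$. By induction and \eqref{eq:hom},
\begin{equation}\label{eq:R}
(\cR a)^{\cR\gamma}=\cR(a^\gamma),\qquad\|\cR a\|_{L^s(\sigma)}\lesssim r^{\dim\sigma/s}\sup_{\text{edges of }\sigma}|a| .
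\end{equation}
If $B$ is a $\K$-form or a smooth connection, $\cR B$ denotes the extension of its restriction to the edges.

\subsection{Gluing local gauges}

\begin{lemma}[Deformation lemma]\label{lem:def}
Let $B$ be a $\K$-form. Suppose that for each cube $Q$ of $\K$ there are a number $\eta_Q\ge0$ and a gauge $\gamma_Q$ on the faces of $Q$ such that
\begin{equation}\label{eq:hyp}
\|B^{\gamma_Q}\|_{L^s(\sigma)}\lesssim\eta_Q\,r^{\dim\sigma/s-1}
\end{equation}
for all faces $\sigma\subset Q$ of positive dimension and all $1\le s<2$. Then there is a $\K$-gauge $g$ such that, for all $1\le s<2$,
$$\|B^g-\cR B\|_{L^s(\R^n)}\lesssim r^{n/s-1}\Big(\sum_Q\eta_Q^s\Big)^{1/s}.$$
\end{lemma}

\begin{proof}
For a face $\sigma$, let $\eta(\sigma)$ be the maximum of $\eta_Q$ over the cubes which meet $\sigma$. We construct $g$ by induction on the dimension so that $E=B^g-\cR B$ satisfies
\begin{equation}\label{eq:ind}
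\|E\|_{L^s(\sigma)}\lesssim\eta(\sigma)\,r^{\dim\sigma/s-1}.
\end{equation}
On the $1$-skeleton we take $g=1$, so that $E=0$ there.

Let $\dim\sigma\ge2$, and suppose that $g$ has been defined on $\pa\sigma$. Choose a cube $Q\supset\sigma$, and write $\gamma=\gamma_Q$ and $\pi=\pi_\sigma$. Put
$$u=\gamma^{-1}g\ \text{ on }\pa\sigma,\qquad g=\gamma\cdot(u\circ\pi)\ \text{ on }\sigma .$$
The new map has the correct trace. We have
$$B^g=(u\circ\pi)^{-1}B^\gamma(u\circ\pi)+\pi^*(u^{-1}du)\quad\text{on }\sigma,$$
while $u^{-1}du=B^g-u^{-1}B^\gamma u$ on $\pa\sigma$. Since $(\cR B)_\sigma=\pi^*((\cR B)|_{\pa\sigma})$, it follows that
$$E_\sigma=(u\circ\pi)^{-1}\big(B^\gamma_\sigma-\pi^*(B^\gamma|_{\pa\sigma})\big)(u\circ\pi)+\pi^*(E|_{\pa\sigma}).$$
Conjugation preserves the norm. Thus \eqref{eq:hom} gives
$$\|E\|_{L^s(\sigma)}\lesssim\|B^\gamma\|_{L^s(\sigma)}+r^{1/s}\|B^\gamma\|_{L^s(\pa\sigma)}+r^{1/s}\|E\|_{L^s(\pa\sigma)}.$$
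Together with \eqref{eq:hyp} and the induction hypothesis, this proves \eqref{eq:ind}.

Finally we sum the $s$-th powers of \eqref{eq:ind} over the cubes. Each cube meets $3^n$ cubes, so the lemma follows.
\end{proof}

The local gauges will come from the following elementary construction.

\begin{lemma}\label{lem:edge}
Let $A$ be smooth on a cube $Q$ which is subdivided into $J^n$ equal cubes. Let $\eta$ be the sum of $h(\pa\sigma)$ over the squares of the subdivision, and parametrize each edge $e$ affinely by $c_e:[0,1]\to e$. There are elements $U_e\in G$ with
$$\ell(U_e)\le C(n,J)\,\eta$$
and with the following property. For any Lipschitz paths $V_e:[0,1]\to G$ from $1$ to $U_e$, there is a Lipschitz gauge $\gamma$ on the $1$-skeleton such that $A^\gamma(c_e')=-V_e'V_e^{-1}$ on every edge $e$.
\end{lemma}

\begin{proof}
Fix a spanning tree of the $1$-skeleton. Define $\gamma$ at the vertices so that
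$$U_e:=\gamma(c_e(1))^{-1}P_{c_e}\gamma(c_e(0))$$
equals $1$ for every edge of the tree. For any other edge, $\ell(U_e)$ is the value of $h$ on the cycle formed by $e$ and the tree. The $2$-skeleton is a finite simply connected complex which depends only on $n$ and $J$. So (H1) gives $\ell(U_e)\le C(n,J)\eta$.

Let $P(t)$ be the transport along $c_e|_{[0,t]}$, and put
$$\gamma(c_e(t))=P(t)\,\gamma(c_e(0))\,V_e(t)^{-1}.$$
This agrees with the values already chosen at both endpoints. The transport of $A^\gamma$ along $c_e|_{[0,t]}$ is $V_e(t)$, which is the assertion.
\end{proof}

\section{Optimal gauge estimates}\label{sec:gauge}

\subsection{Approximation on nested grids}

Fix $q\in(1,n')$. Let $A$ be smooth and compactly supported in $\B_3$, and let $m=\|F_A\|_{L^1(\R^n)}$. For $\tau\in[8,24]^n$ and $k\ge-5$, let $\K_k$ be the grid with vertex set $\tau+r_k\Z^n$. Let $\cR_k$ be its extension operator, and put
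$$A_{[k]}=\cR_kA,\qquad\beta_k=\Big(\sum_{x\in\tau+r_k\Z^n}h_k(x)^q\Big)^{1/q}.$$
The cube $Q_0=\prod_i[\tau_i-32,\tau_i]$ of $\K_{-5}$ contains $[-8,8]^n$. Thus no edge of $\K_{-5}$ meets the support of $A$, and
\begin{equation}\label{eq:top}
A_{[-5]}=0 .
\end{equation}

For $k\ge-4$ the number $16$ is a multiple of $r_k$. The mean of $\beta_k^q$ over $\tau\in[8,24]^n$ is therefore $r_k^{-n}\|h_k\|_{L^q}^q$. By H\"older's inequality, the mean of $r_k^{n-2}\beta_k$ is at most $r_k^{n/q'-2}\|h_k\|_{L^q}$. By Theorem \ref{thm:hol}, we can fix $\tau$ so that
\begin{equation}\label{eq:good}
\sum_{k\ge-4}r_k^{n-2}\beta_k\lesssim m .
\end{equation}

\begin{proposition}\label{prop:approx}
With this choice of $\tau$, and for all $k\ge-5$,
$$\delta_{L^{n',1}}(A,A_{[k]})\lesssim m,\qquad\delta_{L^q}(A,A_{[k]})\lesssim r_k^{1-n/q'}m .$$
\end{proposition}

\begin{proof}
1. \emph{Consecutive grids.} Regard $B=A_{[k+1]}$ as a $\K_k$-form. It agrees with $A$ on the edges of $\K_k$, so $\cR_kB=A_{[k]}$.

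For a cube $Q$ of $\K_k$, let $\eta_Q$ be the sum of $h(\pa\sigma)$ over the squares of $\K_{k+1}$ in $Q$. Apply Lemma \ref{lem:edge} with $J=2$, choosing paths with $|V_e'V_e^{-1}|\le2\ell(U_e)$. We obtain a gauge $\gamma$ with $|A^\gamma|\lesssim\eta_Q/r_k$ on the edges of $\K_{k+1}$ in $Q$. By \eqref{eq:R}, the gauge $\gamma_Q=\cR_{k+1}\gamma$ satisfies \eqref{eq:hyp}.

For $s\ge q$ we have $(\sum_Q\eta_Q^s)^{1/s}\le(\sum_Q\eta_Q^q)^{1/q}\lesssim\beta_{k+1}$. Lemma \ref{lem:def} therefore gives a single gauge $g$ with
$$\|A_{[k+1]}^g-A_{[k]}\|_{L^s}\lesssim r_k^{n/s-1}\beta_{k+1}\qquad\text{for all }q\le s<2 .$$
We use this with $s=q$ and with one fixed $s\in(n',2)$, and apply \eqref{eq:interp}. Since $n/n'-1=n-2$ and $n/q-1=(1-n/q')+(n-2)$, we find
\begin{equation}\label{eq:step}
\begin{aligned}
\delta_{L^{n',1}}(A_{[k+1]},A_{[k]})&\lesssim r_k^{n-2}\beta_{k+1},\\
\delta_{L^q}(A_{[k+1]},A_{[k]})&\lesssim r_k^{1-n/q'}\,r_k^{n-2}\beta_{k+1}.
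\end{aligned}
\end{equation}

2. \emph{Fine grids.} Now let $B$ be the restriction of $A$ to the faces of $\K_l$, where $l\ge0$. By (H3), hypothesis \eqref{eq:hyp} holds with $\eta_Q=r_l^2\sup_Q|F_A|$. At most $C(n)r_l^{-n}$ of these numbers are nonzero. Lemma \ref{lem:def} gives
$$\delta_{L^s}(A,A_{[l]})\lesssim r_l\|F_A\|_{L^\infty}\qquad\text{for }1\le s<2 .$$
Hence both $\delta_{L^{n',1}}(A,A_{[l]})$ and $\delta_{L^q}(A,A_{[l]})$ tend to zero as $l\to\infty$.

3. \emph{Summation.} Add \eqref{eq:step} over the levels $k,\dots,l-1$, using the triangle inequality and \eqref{eq:good}. Then let $l\to\infty$. Since $1-n/q'>0$, both assertions follow.
\end{proof}

\subsection{Proofs of the gauge estimates}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $F_A=0$ on $\B$, the radial gauge of (H3) makes $A$ vanish. Otherwise put $m=\|F_A\|_{L^1(\B)}>0$, and let $\tilde A$ be given by Lemma \ref{lem:ext} with $\varepsilon=m$. Apply Proposition \ref{prop:approx} to $\tilde A$ with $q=(1+n')/2$ and $k=-5$. By \eqref{eq:top} and the embedding $L^2(\B)\subset L^{n',1}(\B)$,
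$$\delta_{L^{n',1}}(A,0)\le\|A-\tilde A\|_{L^{n',1}(\B)}+\delta_{L^{n',1}}(\tilde A,0)\lesssim m .$$
So $\|A^g\|_{L^{n',1}(\B)}\lesssim m$ for some $g\in\cG$. By Lemma \ref{lem:smooth}, we can take $g$ smooth at the cost of adding $m$ to the right-hand side. All constants in this argument depend only on $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rough}]
Here $G$ is the original compact group, realized in some $U(N)$. Exhaust $\Omega$ by an increasing sequence of balls $\Omega_j\Subset\Omega$. By \eqref{eq:moll}, there are mollifications $A^{(j)}$, smooth on $\overline{\Omega_j}$, with
$$\|A^{(j)}-A\|_{L^2(\Omega_j)}\le\frac1j,\qquad\|F_{A^{(j)}}\|_{L^1(\Omega_j)}\le|F_A|(\Omega)+\frac1j .$$
Let $g_j$ be the gauge given by Theorem \ref{thm:main} on $\Omega_j$. The identity
$$dg_j=g_j\,(A^{(j)})^{g_j}-A^{(j)}g_j$$
shows that $(g_j)$ is bounded in $W^{1,n'}_\loc(\Omega)$. Along a subsequence, $g_j\to g$ weakly in this space and almost everywhere. Then $g$ takes values in $G$, and $(A^{(j)})^{g_j}\rightharpoonup A^g$ in $L^{n'}_\loc(\Omega)$.

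The $L^{n',1}$ norm is convex, and it is lower semicontinuous for strong $L^{n'}$ convergence by Fatou's lemma. Hence it is weakly lower semicontinuous. This gives the estimate on each $\Omega_j$, and therefore on $\Omega$.
\end{proof}

\section{Compactness and borderline cases}\label{sec:compact}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
We may assume that $p>1$, and we take $q=p$. Let $\mathcal A$ be the set of smooth connections on $\overline\B$ with $\|F_A\|_{L^1(\B)}\le m_0$. We first show that $\mathcal A$ is totally bounded for $\delta_{L^p}$.

Let $0<\varepsilon<1$ and $A\in\mathcal A$. Take $\tilde A$ as in Lemma \ref{lem:ext}, and choose $\tau$ for $\tilde A$ as in \eqref{eq:good}. By Proposition \ref{prop:approx},
$$\delta_{L^p}(A,\tilde A_{[k]})\lesssim\varepsilon+r_k^{1-n/p'}(m_0+1).$$
Fix $k\ge0$, independently of $A$, so that the last term is at most $\varepsilon$.

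Apply Lemma \ref{lem:edge} to $\tilde A$ on the cube $Q_0\supset\B$, subdivided by $\K_k$. By \eqref{eq:good}, the numbers $\ell(U_e)$ are bounded in terms of $n,p,k$ and $m_0$. Since $G=K\times\R^d$, we can write $U_e=\exp Y_e$ with $Y_e$ in a bounded subset of $\g$ which does not depend on $A$. Choose $V_e(t)=\exp(tY_e)$. Then $a=\tilde A^\gamma$ is constant on each edge. By \eqref{eq:R}, $\tilde A_{[k]}$ is equivalent on $\B$ to $\cR_ka$ by an element of $\cG$.

The forms $\cR_ka$ obtained in this way are translates, by vectors $\tau\in[8,24]^n$, of elements of a bounded subset of a fixed finite dimensional subspace of $L^p$. Their restrictions to $\B$ therefore form a relatively compact subset of $L^p(\B)$. Since $\varepsilon$ is arbitrary, $\mathcal A$ is totally bounded.

We can now pass to a subsequence with $\delta_{L^p}(A^{(j+1)},A^{(j)})<2^{-j}$. By the gauge invariance of $\delta_{L^p}$, we can choose $g_j\in\cG$ inductively so that
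$$\big\|(A^{(j+1)})^{g_{j+1}}-(A^{(j)})^{g_j}\big\|_{L^p(\B)}<2^{-j}.$$
This sequence converges in $L^p(\B)$. By Lemma \ref{lem:smooth}, we can replace each $g_j$ by a smooth gauge while changing $(A^{(j)})^{g_j}$ by at most $2^{-j}$ in $L^p(\B)$.
\end{proof}

We close with two examples which show that the hypotheses are needed.

\begin{example}[Dimension two]\label{ex:plane}
Let $n=2$ and let $G$ be nontrivial. Choose $Y\in\g$ with $\exp Y\ne1$. Let $\chi$ be a smooth nondecreasing function which vanishes near $0$ and equals $1$ on $[1,\infty)$. In polar coordinates $(\rho,\vartheta)$ put
$$A_\varepsilon=\frac Y{2\pi}\,\chi(\rho/\varepsilon)\,d\vartheta .$$
Then $\|F_{A_\varepsilon}\|_{L^1}=|Y|$. Every circle about the origin with radius $\rho\in(\varepsilon,1)$ has holonomy $\exp(-Y)$. In any smooth gauge, the integral of $|A^g_\varepsilon|$ over such a circle is therefore at least $\ell(\exp Y)>0$. It follows that
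$$\|A_\varepsilon^g\|_{L^2(\B)}^2\ge\frac{\ell(\exp Y)^2}{2\pi}\log\frac1\varepsilon ,$$
so Theorem \ref{thm:main} fails in the plane.
\end{example}

\begin{example}[The exponent $n'$]\label{ex:exponent}
Let $G=U(1)$, and take a one-form $a\in C_c^\infty(\B)$ with $da\ne0$. For $\lambda\ge1$ let $A_\lambda$ have the coefficients $\lambda^{n-1}a_i(\lambda x)$. Then $\|F_{A_\lambda}\|_{L^1}$ does not depend on $\lambda$. For every smooth gauge we have $dA_\lambda^g=F_{A_\lambda}$. Testing this identity against $\varphi(\lambda x)$, where $\varphi\in C_c^\infty(\B)$ is a two-form with $\int\langle da,\varphi\rangle\ne0$, we get $\|A^g_\lambda\|_{L^1(\B_{1/\lambda})}\ge c/\lambda$. By H\"older's inequality,
$$\|A^g_\lambda\|_{L^p(\B_{1/\lambda})}\ge c\,\lambda^{n/p'-1},$$
with $c>0$ independent of $g$ and $\lambda$. For $p>n'$ the right-hand side is unbounded, so Theorem \ref{thm:main} cannot hold in $L^p$. For $p=n'$ a fixed amount of the norm concentrates at the origin as $\lambda\to\infty$, so Theorem \ref{thm:compact} fails in $L^{n'}$.
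\end{example}

\end{document}
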